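\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,mathptmx,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{probl}[thm]{Problem}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}{Conjecture}

\newcommand{\gf}{\{0,1\}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\s}{\boldsymbol{s}}

\begin{document}

\title{Subquadratic Depth-2 Circuits for Low-Degree Operators\\ over Every Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every operator with $n$ inputs and $n$ outputs has a circuit with
$n^2$ wires, if arbitrary gates are allowed. Almost all linear
operators were believed to need nearly that many. We show that no
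operator of bounded algebraic degree does, whatever the coefficients
are. There is an absolute constant $c>0$ such that, over every
commutative ring, every operator of algebraic degree $D$ is computed
on boolean inputs by a depth-$2$ circuit with $O(Dn^{2-c/D})$ wires.
The gates are polynomials of degree $O(D)$. In particular, non-linear
gates give a polynomial saving for integer and real matrices, although
they provably give none when the inputs are arbitrary reals. If the
number of outputs is a large enough power of $n$, then $n^{\epsilon}$
wires per output suffice. Over each prime field we prove more: every
operator of bounded algebraic degree has a circuit in Valiant's model
whose width and degree are both polynomially smaller than~$n$. The
linear case of this over $GF_2$ refutes the linearization conjecture
of Jukna and Schnitger.
\end{abstract}

\section{Introduction}

A basic question of circuit complexity is whether non-linear gates can
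help to compute linear operators. Lower bounds for linear circuits can
be attacked by algebraic tools, such as matrix rigidity, and one would
like these bounds to hold for general circuits as well. The question
is most difficult when \emph{arbitrary} functions are allowed as
gates. Counting then gives little, because a single gate can store the
whole matrix.

Over an infinite field, with polynomials as gates, the answer is
classical (cf.~Strassen~\cite{Str}). If a circuit computes $Mx$ for
all vectors $x$, then we can replace each gate by its linear
approximation at the value taken on $x=0$. This gives a linear circuit
for $Mx$ with the same wires. We show that this fails, by a polynomial
factor and over every field, if the circuit only has to be correct on
\emph{boolean} vectors. The saving is not special to linear operators.
It is available for all operators of bounded algebraic degree.

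\subsection{Depth-$2$ circuits}

Let $R$ be a commutative ring with~$1$. An operator
$f=(f_1,\ldots,f_m)$ in $n$ variables has \emph{algebraic degree} at
most $D$ if every $f_i$ is a polynomial over $R$ of total degree at
most~$D$. We always assume $D\geq1$.

A \emph{depth-$2$ circuit} has $n$ inputs, a layer of middle gates,
and $m$ output gates. A middle gate is a function of some inputs. An
output gate is a function of some middle gates and of some inputs; the
wires from these inputs are called \emph{direct}. The \emph{width} of
the circuit is the number of middle gates. Its \emph{degree} is the
largest number of direct wires entering one output gate. The circuit
is \emph{linear} if all its gates are linear.

In the circuits we construct, wires carry elements of $R$ and all
gates are polynomials of small degree. For $R=GF_2$ these are ordinary
boolean circuits. For $R=\ZZ/P\ZZ$ we get a boolean circuit by writing
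the elements in binary. This multiplies the number of wires by at most
$\lceil\log_2P\rceil^2$.

Two measures of such circuits have been studied. One is the total
number of \emph{wires}. Here a lower bound $\Omega(n^{3/2})$ is known
for explicit operators of algebraic degree two~\cite{Che}. The other
is the pair (width, degree), and its interest comes from Valiant's
reduction~\cite{Val}. A boolean circuit of fan-in two, size $O(n)$ and
depth $O(\log n)$ can be turned, for every fixed $\epsilon>0$, into a
depth-$2$ circuit of width $O(n/\log\log n)$ and degree
$n^{\epsilon}$.

\subsection{The linearization conjecture}

For linear circuits, width and degree measure the rigidity of the
matrix. Jukna and Schnitger~\cite{JS11} proposed that general circuits
are no better.

\begin{conj}[Linearization conjecture \cite{JS11}]\label{conj:lin}
A depth-$2$ circuit for a linear operator over $GF_2$ can always be
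replaced by a linear one whose width and degree are not substantially
larger.
\end{conj}

The corresponding question for wires is whether almost all
$n$-by-$n$ matrices need $\Omega(n^2/\log n)$ wires when the gates are
arbitrary; see \cite{JS10,KW}. It was shown in~\cite{JS10} that in
depth $2$ they do, provided that either the middle gates or the output
gates are linear. The same belief for static data structures is
discussed by Dvir, Golovnev and Weinstein~\cite{DGW}. Ko~\cite{Ko}
supported it by proving a logarithmic cell-probe lower bound for
random linear operators.

Some evidence points the other way. Kedlaya and Umans~\cite{KU} gave a
non-linear data structure for polynomial evaluation that has no known
linear counterpart. Lubetzky and Stav~\cite{LS} showed that non-linear
index codes can be polynomially shorter than linear ones. An index
code is a depth-$2$ circuit for the identity operator with prescribed
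direct wires. By \cite[Lemma~2.3]{JS11}, their example therefore
already contradicts the min-rank conjecture of~\cite{JS11}, which is a
stronger form of Conjecture~\ref{conj:lin}. It does not contradict
Conjecture~\ref{conj:lin} itself, because the identity has a linear
circuit of width $0$ and degree~$1$.

The title of a recent preprint~\cite{NL} announces that non-linear
gates help to compute linear boolean maps. Its text was not available
to us, and we claim no priority for the special case of linear
operators over $GF_2$. Our subject is what happens over arbitrary
rings and beyond algebraic degree one.

\subsection{Our results}

In Section~\ref{sec:wires} we prove our main result.

\begin{thm}[Few wires]\label{thm:wires}
There are absolute constants $c,C>0$ with the following property. Over
every commutative ring $R$, every operator $f:\gf^n\to R^n$ of
algebraic degree at most $D$ is computed by a depth-$2$ circuit with
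at most $CD\,n^{2-c/D}$ wires. All its gates are polynomials of degree
at most $CD$.
\end{thm}

The exponent does not depend on the ring. For operators with many
outputs the same construction is nearly optimal.

\begin{thm}[Many outputs]\label{thm:thin}
For every $\epsilon>0$ and $D$ there is a constant $C$ such that the
following holds for all large $n$ and all $m\geq n^C$. Over every
commutative ring $R$, every operator $f:\gf^n\to R^m$ of algebraic
degree at most $D$ is computed by a depth-$2$ circuit with at most
$m/n$ middle gates, in which each output gate has fan-in at most
$n^{\epsilon}$. All gates are polynomials of degree at most~$C$.
\end{thm}

Such a circuit has $O(mn^{\epsilon})$ wires. It is also a non-adaptive
data structure with $m/n$ cells and $n^{\epsilon}$ probes per query.
In contrast, over every field, almost all $m$-by-$n$ $(0,1)$-matrices
need $\Omega(mn/\log(mn))$ wires in linear circuits of any depth
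(Lemma~\ref{lem:count}).

The circuits in these two theorems have many middle gates. In
Section~\ref{sec:common} we use the characteristic of the field to
make the width small as well.

\begin{thm}[Small width and degree]\label{thm:common}
For every prime $p$ and every $D$ there is a constant $c>0$ such that
every operator $f:GF_p^n\to GF_p^n$ of algebraic degree at most $D$ is
computed by a depth-$2$ circuit of width $O(n^{1-c})$ and degree
$O(n^{1-c})$. All its gates are polynomials of degree at most $pD$.
\end{thm}

Since almost all matrices are rigid, the case $p=2$, $D=1$ disproves
Conjecture~\ref{conj:lin}, and quadratic gates suffice for this
(Corollary~\ref{cor:conj}). Section~\ref{sec:limits} contains two
simple limits on what non-linear gates can do.

Our exponents are very small, and we have not tried to optimize them.
We also do not reach the degree $n^{\epsilon}$ of Valiant's reduction.
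So it remains open whether rigidity implies super-linear lower bounds
for general log-depth circuits.

All three theorems rest on one construction, given in
Section~\ref{sec:buckets}. Each output gate hashes the inputs into few
buckets and sees only the bucket sums. From these it computes its
answer up to an error. The errors of different outputs are so strongly
correlated that few middle gates can supply all of them.

Several ingredients are borrowed. Splitting a polynomial into terms
that each miss many coordinates of an index is the idea behind the
simultaneous-message protocols of~\cite{BGKL} and the private
information retrieval schemes of~\cite{BIK}. The sets of coordinates
we use form a design as in~\cite{NW}. Lemma~\ref{lem:kron}, on the
non-rigidity of Kronecker powers, is due to Alman~\cite{Alm} (see also
\cite{AW,Kiv}), and Lemma~\ref{lem:split} uses the same kind of
concentration argument.

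\section{Bucket sums}\label{sec:buckets}

We write $[L]=\{1,\ldots,L\}$. Fix positive integers $Q,L,t$, a finite
set $\Gamma$ of \emph{slots}, and a set $\cC\subseteq[L]^t$ of
\emph{columns}. The set of \emph{coordinates} is
$V=\Gamma\times[t]\times[L]$, and the set of \emph{rows} is
$\Omega=[Q]^V$. Outputs will be indexed by rows and inputs by columns.

Let $\Phi$ be the $R$-module of all functions $\varphi:\Omega\to R$.
Say that $\varphi$ \emph{ignores} a set $W\subseteq V$ if $\varphi(s)$
does not depend on the coordinates of $s$ in $W$. Such a function is
specified by only $|\Omega|/Q^{|W|}$ values. A function that ignores
two sets also ignores their union.

The \emph{key} of a column $j$ in a slot $\gamma$ at a row $s$ is
\[
\kappa_{\gamma,j}(s)=(s_{\gamma,1,j_1},\ldots,s_{\gamma,t,j_t})\in[Q]^t\,.
\]
For a vector $x\in R^{\cC}$ and for $v\in[Q]^t$, define the
\emph{bucket sum}
\[
z_{\gamma,v}(s,x)=\sum_{j\in\cC:\ \kappa_{\gamma,j}(s)=v}x_j\,.
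\]
It depends on $s$ only through the coordinates in the slot $\gamma$.

Let $s[\gamma,j\gets v]$ be the row obtained from $s$ by overwriting
each coordinate $(\gamma,r,j_r)$ with $v_r$, for $r\in[t]$. For
columns $i$ and $j$, define a linear map $U_{\gamma,j,i}:\Phi\to\Phi$
by
\[
(U_{\gamma,j,i}\,\varphi)(s)=\varphi\big(s[\gamma,j\gets\kappa_{\gamma,i}(s)]\big)\,.
\]
That is, the key of $j$ is overwritten with the key of $i$. In
particular, $U_{\gamma,j,j}$ is the identity map $I$. Finally, put
\begin{equation}\label{eq:HZ}
Z_{\gamma,j}(x)=\sum_{i\in\cC,\ i\neq j}x_i\,U_{\gamma,j,i}
\qquad\mbox{and}\qquad
H_{\gamma,j}(x)=x_jI+Z_{\gamma,j}(x)=\sum_{i\in\cC}x_i\,U_{\gamma,j,i}\,.
\end{equation}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] Maps $U$ that belong to different slots commute. If
$\varphi$ ignores a set of coordinates outside the slot $\gamma$, then
so does $U_{\gamma,j,i}\,\varphi$.
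\item[(b)] For every $\varphi$, the function $U_{\gamma,j,i}\,\varphi$
ignores the set $\{(\gamma,r,j_r)\colon i_r\neq j_r\}$.
\item[(c)] If $\gamma_1,\ldots,\gamma_e$ are distinct slots, then for
all columns $j^1,\ldots,j^e$ and vectors $x^1,\ldots,x^e$,
\[
\Big(\prod_{g=1}^eH_{\gamma_g,j^g}(x^g)\,\varphi\Big)(s)
=\sum_{v^1,\ldots,v^e}
\varphi\big(s[\gamma_1,j^1\gets v^1]\cdots[\gamma_e,j^e\gets v^e]\big)
\prod_{g=1}^e z_{\gamma_g,v^g}(s,x^g)\,.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The substitution that defines $U_{\gamma,j,i}$ reads and changes only
coordinates in the slot $\gamma$. This gives~(a). If $i_r\neq j_r$,
then the substitution overwrites the coordinate $(\gamma,r,j_r)$ and
does not read it. This gives~(b).

For (c), group the columns $i$ in (\ref{eq:HZ}) by their keys. We get
\[
(H_{\gamma,j}(x)\varphi)(s)=\sum_v z_{\gamma,v}(s,x)\,\varphi(s[\gamma,j\gets v])\,.
\]
Now apply this $e$ times. Overwriting coordinates in one slot does not
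change the bucket sums of another slot.
\end{proof}

By (c), a gate that sees only the bucket sums of its row can evaluate
any multilinear polynomial in maps $H$ of distinct slots. Each such
map is the wanted term $x_jI$ plus an error $Z$. By (a) and (b), a
product of \emph{many} errors produces functions that ignore many
coordinates, and these are cheap to store. So we need a polynomial in
which all products of \emph{few} errors cancel.

\begin{ex}\rm
Take three slots and a bit $\lambda=x_j$, and write $H_l=\lambda I+Z_l$
for $l=1,2,3$. Since $\lambda^2=\lambda$, we have
\[
H_1H_2+H_2H_3+H_3H_1-2H_1H_2H_3
=\lambda I+(1-2\lambda)(Z_1Z_2+Z_2Z_3+Z_3Z_1)-2Z_1Z_2Z_3\,.
\]
The coefficient of a single error $Z_l$ is $2\lambda-2\lambda^2$, and
it vanishes because $\lambda$ is a bit. The left-hand side is the
majority polynomial in three variables.
\end{ex}

\section{Circuits with few wires}\label{sec:wires}

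Let $E=2h-1$, and let $\Maj\in\ZZ[y_1,\ldots,y_E]$ be the multilinear
polynomial that agrees with the majority function on $\gf^E$. Write
\[
\Maj(\lambda+\zeta_1,\ldots,\lambda+\zeta_E)
=\sum_{B\subseteq[E]}c_B(\lambda)\prod_{l\in B}\zeta_l\,,
\]
where $c_B\in\ZZ[\lambda]$ has degree at most $E-|B|$.

\begin{lem}\label{lem:maj}
If $\lambda\in\gf$, then $c_{\emptyset}(\lambda)=\lambda$, and
$c_B(\lambda)=0$ whenever $0<|B|<h$.
\end{lem}

\begin{proof}
Let $|B|<h$, and set $\zeta_l=0$ for all $l\notin B$. Then at least
$h$ arguments of $\Maj$ equal $\lambda$. So $\Maj$ takes the value
$\lambda$ on all boolean values of its other arguments. A multilinear
polynomial that is constant on a boolean cube is a constant
polynomial.
\end{proof}

We now fix the parameters. Given $D$ and integers $\ell\geq36$ and
$u\geq1$, let
\begin{equation}\label{eq:par}
Q=2^{\ell},\quad t=\ell u,\quad L=4Q^{2\ell},\quad
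h=16\ell^2,\quad E=2h-1,\quad \Gamma=[D]\times[E]\,.
\end{equation}
The number of buckets per slot, the number of columns and the number
of rows will be
\[
K=Q^t=2^{\ell^2u},\qquad N=K^{\ell},\qquad m_0=|\Omega|=K^{DEL}\,.
\]
At most $2^tL^{t/2}$ words of $[L]^t$ are at Hamming distance less
than $t/2$ from a given word, and $L^t/(2^tL^{t/2})=N$. Hence we can
greedily choose a set $\cC$ of $N$ columns, any two of which differ in
at least $t/2$ positions.

\begin{lem}\label{lem:block}
Let $f$ be an operator of algebraic degree at most $D$ with $bN$
boolean inputs and $m_0$ outputs. Then $f$ is computed by a depth-$2$
circuit without direct wires, whose gates are polynomials of degree at
most $DE$, and which has the following properties.
\begin{enumerate}
\item There are $DE\,K^{L+1}b$ linear middle gates that do not depend
on $f$. Each input feeds $DE\,K^L$ of them.
\item There are at most $Dm_0/N^3$ further middle gates.
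\item Each output gate has fan-in at most $DE\,Kb+DK^{35}$.
\end{enumerate}
\end{lem}

\begin{proof}
We first describe the sets of coordinates that the errors will ignore.
Let $\cW$ be the family of all sets
\[
W=\{((\nu,l),r,c_r)\colon r\in S,\ l\in B_r\}\,,
\]
where $\nu\in[D]$, $S\subseteq[t]$ has size $u$, and, for each
$r\in S$, we have $c_r\in[L]$ and $B_r\subseteq[E]$ with $|B_r|=h/4$.
By (\ref{eq:par}),
\begin{equation}\label{eq:W}
Q^{|W|}=Q^{uh/4}=N^4
\qquad\mbox{and}\qquad
|\cW|\leq D\,2^t(L2^E)^u=D\,2^{(34\ell^2+\ell+1)u}\leq DK^{35}\,.
\end{equation}

\begin{clm}\label{clm:ignore}
Let $\nu\in[D]$, $j\in\cC$ and $B\subseteq[E]$ with $|B|\geq h$. For
each $l\in B$, let $i^l\neq j$ be a column. Then, for every
$\psi\in\Phi$, the function $\prod_{l\in B}U_{(\nu,l),j,i^l}\,\psi$
ignores some $W\in\cW$.
\end{clm}

\begin{proof}[Proof of Claim]
Fix $h$ elements of $B$. For $r\in[t]$, let $d_r$ be the number of
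these elements $l$ with $i^l_r\neq j_r$. Then $d_r\leq h$ and
$\sum_rd_r\geq ht/2$. If fewer than $t/3$ positions had $d_r\geq h/4$,
this sum would be smaller than $ht/3+(2t/3)(h/4)=ht/2$. So at least
$t/3\geq u$ positions have $d_r\geq h/4$.

By Lemma~\ref{lem:basic}(a,b), the function ignores all coordinates
$((\nu,l),r,j_r)$ with $l\in B$ and $i^l_r\neq j_r$. These contain a
member of $\cW$, with $c_r=j_r$.
\end{proof}

Split the input into blocks $x_1,\ldots,x_b\in\gf^{\cC}$, and view
$f(x)$ as an element of $\Phi$. Since the inputs are bits, we may
repeat variables and write every non-constant monomial as a product of
exactly $D$ variables. So $f$ is a constant plus a sum of terms
\begin{equation}\label{eq:term}
x_{\beta_1,j^1}\cdots x_{\beta_D,j^D}\cdot\varphi
\qquad\mbox{with $\varphi\in\Phi$.}
\end{equation}
For one such term, put
\[
P_{\nu}(x)=\Maj\big(H_{(\nu,1),j^{\nu}}(x_{\beta_{\nu}}),\ldots,
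H_{(\nu,E),j^{\nu}}(x_{\beta_{\nu}})\big)\,,\qquad \nu=1,\ldots,D\,.
\]
All maps $H$ occurring here belong to different slots, and hence
commute. By Lemma~\ref{lem:basic}(c), the value of
$P_1(x)\cdots P_D(x)\varphi$ at a row $s$ is a polynomial of degree at
most $DE$ in the bucket sums $z_{\gamma,v}(s,x_{\beta})$.

On the other hand, Lemma~\ref{lem:maj} gives, for boolean $x$,
\[
P_{\nu}(x)=x_{\beta_{\nu},j^{\nu}}\,I
+\sum_{|B|\geq h}c_B(x_{\beta_{\nu},j^{\nu}})
\prod_{l\in B}Z_{(\nu,l),j^{\nu}}(x_{\beta_{\nu}})\,.
\]
Multiply these $D$ expressions and apply the result to $\varphi$. The
product of the first summands gives (\ref{eq:term}). Every other
product contains, for some $\nu$, at least $h$ maps $Z_{(\nu,l),j^{\nu}}$.
As the maps commute, we may apply these last. Expand all maps $Z$ by
(\ref{eq:HZ}) and use Claim~\ref{clm:ignore}. The product becomes a
sum of terms $q(x)\psi$, where $q$ is a polynomial of degree at most
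$DE$, and $\psi\in\Phi$ does not depend on $x$ and ignores some
$W\in\cW$.

Summing over all terms of $f$, we obtain, for all rows $s$ and all
boolean $x$,
\begin{equation}\label{eq:circuit}
f_s(x)=g_s(x)-\sum_{W\in\cW}J_{W,s}(x)\,.
\end{equation}
Here $g_s$ is a polynomial of degree at most $DE$ in the $DE\,Kb$
bucket sums of the row $s$. Each $J_{W,s}$ is a polynomial in $x$ of
degree at most $DE$, and it depends on $s$ only through the
coordinates outside~$W$.

Put all bucket sums and all polynomials $J_{W,s}$ on the middle layer,
and let the output gates compute (\ref{eq:circuit}). There are $DE$
slots, and the coordinates of one slot take $Q^{tL}=K^L$ values. Each
value partitions every block into $K$ buckets. This gives the first
property. By (\ref{eq:W}), the number of gates $J_{W,s}$ is at most
$DK^{35}m_0/N^4\leq Dm_0/N^3$, and each output reads at most $DK^{35}$
of them.
\end{proof}

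\begin{proof}[Proof of Theorem~\ref{thm:wires}]
Take $\ell=36$. Then $E$ and $L$ are absolute constants, and so is
$c=35/(EL)$. If $m_0>n$ already for $u=1$, then
$n^{c/D}\leq2^{35\ell^2}$, and the trivial circuit with $n^2$ direct
wires suffices. Otherwise take the largest $u$ with $m_0\leq n$. Then
\[
K^{35}\geq2^{-35\ell^2}n^{c/D}
\qquad\mbox{and}\qquad
K^{35}\leq N\leq K^L\leq\sqrt n\,.
\]
Adding dummy inputs and outputs, split the inputs into $b\leq2n/N$
blocks, and the outputs into at most $2n/m_0$ groups of size $m_0$.
Apply Lemma~\ref{lem:block} to each group, using the same linear
middle gates for all groups. Then delete the dummies.

At most $DE\,n^{3/2}$ wires enter the linear middle gates, and at most
$2Dn^2/N^3$ enter the other middle gates. At most
$2DE\,n^2/K^{35}+Dn^{3/2}$ wires enter the output gates. Since
$n^{3/2}\leq n^2/K^{35}$, the total is at most $6DE\,n^2/K^{35}$,
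which is $O(Dn^{2-c/D})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Take $\ell=\max\{36,\lceil36/\epsilon\rceil\}$, $b=1$, and the
smallest $u$ with $N\geq n$. Then $N\leq2^{\ell^3}n$ and
$K=O(n^{1/\ell})$. Put $C=DEL$. For large $n$ and $m\geq n^C$, we have
$m_0=N^{C/\ell}\leq m/n^2$.

Split the outputs into at most $2m/m_0$ groups and apply
Lemma~\ref{lem:block} as before. The number of middle gates is at most
\[
DE\,K^{L+1}+2Dm/N^3\leq DE\,m_0+2Dm/n^3\leq m/n\,.
\]
The fan-in of an output gate is at most
$DE\,K+DK^{35}=O(n^{35/\ell})$, which is at most $n^{\epsilon}$ for
large~$n$.
\end{proof}

Taking $R=\ZZ/P\ZZ$, we obtain boolean circuits for operators that are
defined over the integers.

\begin{cor}\label{cor:bool}
Fix $D$. Let $f:\gf^n\to\gf^n$ have coordinates
$f_i(x)=\theta_i(q_i(x))$, where the $q_i$ are integer polynomials of
degree at most $D$ with $|q_i(x)|\leq n^{O(1)}$ on $\gf^n$, and the
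$\theta_i:\ZZ\to\gf$ are arbitrary. Then $f$ has a boolean depth-$2$
circuit with $O(n^{2-c/D}\log^2n)$ wires.
\end{cor}

\begin{proof}
Choose $P=n^{O(1)}$ so large that $q_i(x)\bmod P$ determines $q_i(x)$.
Apply Theorem~\ref{thm:wires} over $\ZZ/P\ZZ$, write the values of the
middle gates in binary, and let the $i$th output gate apply
$\theta_i$.
\end{proof}

This covers, for example, matrix-vector products over the boolean
semiring, and layers of threshold gates with polynomially bounded
weights.

To compare with linear circuits, we recall a standard count. By a
theorem of R\'onyai, Babai and Ganapathy~\cite{RBG}, a sequence of $k$
polynomials of degree at most $\Delta$ in $S$ variables over a field
has at most $\binom{k\Delta+S}{S}$ zero-patterns.

\begin{lem}\label{lem:count}
Over every field, almost all $m$-by-$n$ $(0,1)$-matrices $M$ require
$\Omega(mn/\log(mn))$ wires in any linear circuit that computes $Mx$
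on $\gf^n$.
\end{lem}

\begin{proof}
For $S\leq mn$, circuits with at most $S$ wires have $(mn)^{O(S)}$
possible graphs. Fix one. The entries of the matrix computed are
polynomials of degree at most $S$ in the coefficients on the wires. So
they have at most $\binom{mnS+S}{S}=(mn)^{O(S)}$ zero-patterns. A
$(0,1)$-matrix is determined by its zero-pattern, and there are
$2^{mn}$ such matrices.
\end{proof}

\section{Circuits of small width and degree}\label{sec:common}

In this section $F=GF_p$, and $p$ and $D$ are fixed. We want the
output gates to read few \emph{inputs}, whereas a bucket sum is not an
input and the bucket sums of one row involve all inputs. To overcome
this, we first build a gadget of constant size and take its tensor
powers. We then show that a constant number of changes of basis turn
the linear forms being read into single coordinates.

\subsection{A gadget of constant size}

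We consider multilinear maps with $pD$ arguments, divided into $D$
groups of $p$ arguments each. Call such a map \emph{cyclic} if it is
invariant under the cyclic shift of the arguments in any one group.
Let $e_i$ denote the $i$th unit vector. The \emph{diagonal value} of
the map at $(i^1,\ldots,i^D)$ is its value when, for every $\nu$, all
arguments in the $\nu$th group equal $e_{i^{\nu}}$.

\begin{lem}\label{lem:gadget}
There are a finite set $\Omega$ of size $m_0$, integers
$K\leq k\leq a\leq m_0$ with
\begin{equation}\label{eq:gain}
m_0K\leq ak/2\,,
\end{equation}
vectors $y_s\in F^a$, and spaces $X_s$ of linear forms on $F^k$ with
$\dim X_s\leq K$, for $s\in\Omega$, such that the following holds. For
every $y\in F^a$ and $(j^1,\ldots,j^D)\in[k]^D$ there is a multilinear
map $T:(F^k)^{pD}\to F^a$ such that:
\begin{enumerate}
\item[(i)] $T=\sum_{s\in\Omega}y_sT_s$, where $T_s\in X_s^{\otimes pD}$;
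\item[(ii)] $T$ is cyclic;
\item[(iii)] the diagonal value of $T$ is $y$ at $(j^1,\ldots,j^D)$,
and is zero elsewhere.
\end{enumerate}
\end{lem}

\begin{proof}
Use Section~\ref{sec:buckets} with $R=F$, $t=1$,
$\Gamma=[D]\times\ZZ_{p+1}$, $\cC=[L]$, and
\[
Q=4D^2(p+1)^3,\qquad K=D(p+1)Q,\qquad L=k=4K\,.
\]
Since $t=1$, a coordinate is just a pair consisting of a slot and a
column. Let $X_s$ be the span of the $K$ bucket sums
$z_{\gamma,v}(s,\cdot)$.

Let $\cJ\subseteq\Phi$ be the span of all functions that ignore a set
of the form $\{((\nu,l),j),((\nu,l'),j)\}$ with $l\neq l'$. There are
at most $Dk(p+1)^2/2=Q^2/2$ such sets. Hence $\dim\cJ\leq m_0/2$, and
$a=\dim(\Phi/\cJ)$ is at least $m_0/2$. This gives (\ref{eq:gain}).
Also $a\geq k$, because $m_0=Q^{D(p+1)k}\geq2k$.

Identify $\Phi/\cJ$ with $F^a$, and let $y_s$ be the class of the
indicator function of the row $s$. The class of any $\psi\in\Phi$ is
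then $\sum_s\psi(s)y_s$.

Let $\varphi\in\Phi$ represent $y$. For the arguments $x^1,\ldots,x^p$
of the $\nu$th group, put
\[
P_{\nu}=\sum_{l\in\ZZ_{p+1}}\ \prod_{g=1}^pH_{(\nu,l+g),j^{\nu}}(x^g)\,.
\]
Let $T$ be the class of $P_1\cdots P_D\,\varphi$. Every product here
uses distinct slots, so (i) follows from Lemma~\ref{lem:basic}(c).

Now write $\lambda_g$ for the $j^{\nu}$th entry of $x^g$, and expand
$P_{\nu}$ by (\ref{eq:HZ}). Since $p+1=1$ in $F$, the terms with at
most one map $Z$ sum to
\[
P'_{\nu}=\lambda_1\cdots\lambda_p\,I+
\sum_{g=1}^p\Big(\prod_{g'\neq g}\lambda_{g'}\Big)
\sum_{l\in\ZZ_{p+1}}Z_{(\nu,l),j^{\nu}}(x^g)\,.
\]
Each remaining term contains maps $Z$ from two different slots
$(\nu,l)$ and $(\nu,l')$. By Lemma~\ref{lem:basic}(a,b), its image
lies in $\cJ$. Maps with different values of $\nu$ commute, so $T$ is
also the class of $P'_1\cdots P'_D\,\varphi$.

The map $P'_{\nu}$ is symmetric in $x^1,\ldots,x^p$, which gives~(ii).
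Finally, let $x^1=\cdots=x^p=e_i$. If $i=j^{\nu}$, then all
$\lambda_g$ equal $1$ and all maps $Z$ vanish, so $P'_{\nu}=I$.
Otherwise all $\lambda_g$ equal $0$, and $P'_{\nu}=0$ because
$p\geq2$. This gives~(iii).
\end{proof}

\subsection{Tensor powers}

Fix $\tau\geq1$. For $\s=(s_1,\ldots,s_{\tau})\in\Omega^{\tau}$, put
\[
y_{\s}=y_{s_1}\otimes\cdots\otimes y_{s_{\tau}}
\qquad\mbox{and}\qquad
X_{\s}=X_{s_1}\otimes\cdots\otimes X_{s_{\tau}}\,.
\]
In the next two lemmas, $f$ is an operator with $a^{\tau}$ outputs,
indexed by $[a]^{\tau}$. Its input consists of $b$ blocks
$x_1,\ldots,x_b$, each indexed by $[k]^{\tau}$. We assume that the
coordinates of $f$ are homogeneous polynomials of degree~$D$.

\begin{lem}\label{lem:power}
We have $f(x)=\sum_{\s}y_{\s}\,g_{\s}(x)$ for all $x$ over $F$, where
$g_{\s}$ is a polynomial of degree at most $pD$ in the values
$\xi(x_{\beta})$ with $\xi\in X_{\s}$ and $\beta\in[b]$.
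\end{lem}

\begin{proof}
By linearity, we may assume that
\[
f(x)=x_{\beta_1,j^1}\cdots x_{\beta_D,j^D}\cdot y\,,
\qquad\mbox{where $y=y^1\otimes\cdots\otimes y^{\tau}$.}
\]
For each $r\in[\tau]$, let $T_r$ be the map given by
Lemma~\ref{lem:gadget} for the vector $y^r$ and the tuple
$(j^1_r,\ldots,j^D_r)$. Put $T=T_1\otimes\cdots\otimes T_{\tau}$. Then
$T$ is cyclic. Its diagonal value is $y$ at $(j^1,\ldots,j^D)$ and is
zero elsewhere. Moreover, $T=\sum_{\s}y_{\s}T_{\s}$ with
$T_{\s}\in X_{\s}^{\otimes pD}$.

Substitute $x_{\beta_{\nu}}$ for all $p$ arguments of the $\nu$th
group, for every $\nu$. The result has the form required in the lemma.
To compute it, expand every argument in unit vectors. The group
$\ZZ_p^D$ acts on the $pD$-tuples of indices by cyclic shifts, and the
summand is constant on each orbit. Orbits with more than one element
have size divisible by $p$, and contribute nothing. The fixed points
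are the tuples that are constant within each group. So the result is
\[
x_{\beta_1,j^1}^p\cdots x_{\beta_D,j^D}^p\cdot y=f(x)\,. \qedhere
\]
\end{proof}

By a \emph{$(w,d)$-circuit} we mean a depth-$2$ circuit of width at
most $w$ and degree at most $d$. Suppose that two operators have a
$(w_1,d_1)$-circuit and a $(w_2,d_2)$-circuit. Keeping the middle
gates of both, as functions of the original input, we obtain a
$(w_1+w_2,d_1d_2)$-circuit for their composition and a
$(w_1+w_2,d_1+d_2)$-circuit for their sum.

We will use Hoeffding's inequality in the following form. A sum of at
most $\tau$ independent $(0,1)$-variables exceeds its mean by
$\gamma\tau$ or more with probability at most $e^{-2\gamma^2\tau}$,
and the same bound holds for the lower tail.

For each $\sigma\in\Omega$, fix an invertible $a$-by-$a$ matrix
$A_{\sigma}$ such that $A_{\sigma}y_{\sigma}$ is a multiple of $e_1$.
Fix also an invertible $k$-by-$k$ matrix $B_{\sigma}$ such that the
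span of its first $K$ rows contains $X_{\sigma}$. Put
$\theta=2/(9m_0^2)$.

\begin{lem}\label{lem:split}
We have
\[
f(x)=\sum_{\sigma\in\Omega}(A_{\sigma}^{-1})^{\otimes\tau}\,
G_{\sigma}\big(B_{\sigma}^{\otimes\tau}x_1,\ldots,B_{\sigma}^{\otimes\tau}x_b\big)\,,
\]
where each $G_{\sigma}$ has an
$(a^{\tau}e^{-\theta\tau},\,bk^{\tau}e^{-\theta\tau})$-circuit whose
gates are polynomials of degree at most $pD$.
\end{lem}

\begin{proof}
In every $\s\in\Omega^{\tau}$ some symbol $\sigma$ occurs at least
$\tau/m_0$ times. Assign $\s$ to one such symbol. Let $f_{\sigma}$ be
the sum of the terms $y_{\s}g_{\s}$ of Lemma~\ref{lem:power} over all
$\s$ assigned to $\sigma$. Let $G_{\sigma}$ be the operator
$A_{\sigma}^{\otimes\tau}f_{\sigma}$, written in the new variables
$x'_{\beta}=B_{\sigma}^{\otimes\tau}x_{\beta}$. This gives the stated
identity.

Let $\s$ be assigned to $\sigma$, and let $S=\{r\colon s_r=\sigma\}$.
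The $i$th entry of $A_{\sigma}^{\otimes\tau}y_{\s}$ can be nonzero
only if $i_r=1$ for all $r\in S$. The polynomial $g_{\s}$ involves a
variable $x'_{\beta,j}$ only if $j_r\leq K$ for all $r\in S$. Hence
the $i$th output of $G_{\sigma}$ involves $x'_{\beta,j}$ only if
\begin{equation}\label{eq:pattern}
|\{r\colon i_r=1\mbox{ and }j_r\leq K\}|\geq\tau/m_0\,.
\end{equation}

Call $i\in[a]^{\tau}$ \emph{heavy} if more than $4\tau/(3a)$ of its
entries equal $1$. Since $a\leq m_0$, Hoeffding's inequality shows
that there are at most $a^{\tau}e^{-\theta\tau}$ heavy outputs. We put
these on the middle layer.

Now let $i$ be an output that is not heavy, and choose
$j\in[k]^{\tau}$ uniformly at random. By (\ref{eq:gain}), the
left-hand side of (\ref{eq:pattern}) has mean at most
\[
\frac{4\tau}{3a}\cdot\frac Kk\leq\frac{2\tau}{3m_0}\,.
\]
So (\ref{eq:pattern}) holds with probability at most
$e^{-\theta\tau}$. Thus $bk^{\tau}e^{-\theta\tau}$ direct wires are
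enough for this output.
\end{proof}

It remains to carry out the changes of basis. We include the short
proof of the known fact that we need.

\begin{lem}[Alman \cite{Alm}]\label{lem:kron}
For every invertible $q$-by-$q$ matrix $A$ with $q\geq2$, and every
$\eta>0$, there is a $\delta>0$ such that $A^{\otimes\tau}$ has a
linear $(O(q^{\tau}e^{-\delta\tau}),\,e^{\eta\tau})$-circuit for
all~$\tau$.
\end{lem}

\begin{proof}
The matrix $A$ is a product of diagonal matrices and of matrices that
add a multiple of one coordinate to another. Circuits can be composed,
and Kronecker powers of diagonal matrices are diagonal. So it is
enough to treat a matrix that adds a multiple of the second coordinate
to the first.

For such a matrix, the entry $(i,j)$ of $A^{\otimes\tau}$ is nonzero
only if $j$ arises from $i$ by changing some $1$'s to $2$'s. Let
$0<\gamma\leq1/4$. Put on the middle layer all outputs $i$ with more
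than $(1/q+\gamma)\tau$ ones, and all inputs $j$ with fewer than
$(1/q-\gamma)\tau$ ones. These are at most
$2q^{\tau}e^{-2\gamma^2\tau}$ gates.

Any other output $i$ needs direct wires only from those $j$ that arise
from $i$ by at most $2\gamma\tau$ changes. Their number is at most
$\sum_{s\leq2\gamma\tau}\binom{\tau}{s}$, which is at most
$e^{\eta\tau}$ if $\gamma$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:common}]
Make $f$ homogeneous of degree $D$ by adding a variable, which we
later fix to $1$. Take the smallest $\tau\geq1$ with $a^{\tau}\geq n$,
and let $b=\lceil(n+1)/k^{\tau}\rceil$. Since $k\leq a$, both
$a^{\tau}$ and $bk^{\tau}$ are $O(n)$. Add dummy inputs and outputs,
and apply Lemma~\ref{lem:split}.

Apply Lemma~\ref{lem:kron} with $\eta=\theta/4$ to the finitely many
matrices $A_{\sigma}^{-1}$ and $B_{\sigma}$, and let
$\delta\leq\theta/2$ be suitable for all of them. Compose the three
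circuits for each $\sigma$, and add up the $m_0$ results. We obtain a
circuit of width
\[
O\big((a^{\tau}+bk^{\tau})e^{-\delta\tau}\big)=O(ne^{-\delta\tau})
\]
and degree
\[
m_0\cdot e^{\eta\tau}\cdot bk^{\tau}e^{-\theta\tau}\cdot e^{\eta\tau}
=O(ne^{-\delta\tau})\,.
\]
Since $a^{\tau}\geq n$, both are $O(n^{1-c})$ with $c=\delta/\ln a$.
The circuits composed with $G_{\sigma}$ are linear, so all gates are
still polynomials of degree at most $pD$.
\end{proof}

\begin{cor}\label{cor:conj}
Conjecture~\ref{conj:lin} is false. Every $n$-by-$n$ matrix over
$GF_2$ has a depth-$2$ circuit with quadratic gates whose width and
degree are $O(n^{1-c})$, but almost no matrix has a linear
$(n/8,n/8)$-circuit.
\end{cor}

\begin{proof}
The first claim is Theorem~\ref{thm:common} for $p=2$ and $D=1$. A
matrix with a linear $(n/8,n/8)$-circuit is the sum of a matrix of
rank at most $n/8$ and a matrix with at most $n/8$ ones in each row.
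There are at most $2^{n^2/4}\cdot2^{0.55n^2}=2^{0.8n^2}$ such sums.
\end{proof}

\section{Limits of non-linear gates}\label{sec:limits}

We record two easy bounds in the other direction, both for boolean
circuits with arbitrary gates. The first says that linearization is
always possible if the degree may be multiplied by the width.

\begin{prop}\label{prop:lin}
If $Mx$ has a $(w,d)$-circuit, then it has a linear
$(w,(w+1)d)$-circuit.
\end{prop}

\begin{proof}
Greedily choose rows of $M$, each at Hamming distance more than
$(w+1)d$ from the span of the earlier ones. If the process stops after
at most $w$ rows, put the chosen linear forms on the middle layer.
This gives the desired circuit.

Suppose that we can choose $w+1$ rows. Set to zero the at most
$(w+1)d$ inputs that are directly wired to these outputs. The chosen
rows remain linearly independent on the other inputs. So these outputs
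jointly take $2^{w+1}$ values. But they now depend only on the $w$
middle gates, a contradiction.
\end{proof}

The second bound concerns wires. Ko~\cite{Ko} proved a lower bound
$\Omega(n\log^{1/\Delta}n)$ for random linear operators in depth
$\Delta$, which also holds for approximate computation. For exact
computation, counting gives more.

\begin{prop}\label{prop:lower}
For almost all $n$-by-$n$ matrices $M$ over $GF_2$, every circuit for
$Mx$, of any depth, has more than $\frac15n\log_2n$ wires.
\end{prop}

\begin{proof}
Consider a circuit with $S\leq\frac15n\log_2n$ wires. We may assume
that it has at most $S+n$ gates. Call a gate \emph{large} if its
fan-in exceeds $\frac12\log_2n$. There are at most $2n/5$ large gates.

The matrix $M$ is determined by the graph of the circuit, the truth
tables of the gates that are not large, and the values of the large
gates on the $n$ unit vectors. This description takes
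$O(n\log^2n)+(S+n)\sqrt n+2n^2/5=(2/5+o(1))n^2$ bits.
\end{proof}

\section{Conclusion and open problems}

We have shown that, with arbitrary gates, no operator of bounded
algebraic degree needs $n^{2-o(1)}$ wires. Over an arbitrary ring the
saving comes from the identity $x^2=x$, and over $GF_p$ it comes from
$x^p=x$. The results are summarized in Table~\ref{tab:1}.

The main remaining question is how far the saving goes.
Theorem~\ref{thm:thin} is nearly optimal, but it needs many more
outputs than inputs. For square matrices, there is a wide gap between
Theorem~\ref{thm:wires} and Proposition~\ref{prop:lower}.

\begin{probl}
Does every $n$-by-$n$ matrix have, for each $\epsilon>0$, a circuit of
constant depth with arbitrary gates and $n^{1+\epsilon}$ wires?
\end{probl}

Corollary~\ref{cor:conj} excludes a linearization that loses only
constant or polylogarithmic factors. It does not exclude one that
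raises the degree to a fixed power, and this would still be enough for
log-depth circuits.

\begin{probl}
Suppose that $Mx$ has a $(w,d)$-circuit over $GF_2$. Must it have a
linear $(O(w),d^{O(1)})$-circuit?
\end{probl}

Finally, the proof of Theorem~\ref{thm:common} depends on the
characteristic in an essential way, whereas that of
Theorem~\ref{thm:wires} does not.

\begin{probl}
Does every real $n$-by-$n$ matrix have an $(o(n),o(n))$-circuit that
is correct on boolean inputs and whose gates are polynomials of
bounded degree?
\end{probl}

\begin{table}[htbp]
\caption{Depth-$2$ circuits for linear operators. The bounds for
linear gates hold for almost all $(0,1)$-matrices. The bounds for
non-linear gates hold for all matrices, and extend to all operators of
bounded algebraic degree.}
\label{tab:1}
\begin{center}
\begin{tabular}{llll}
\hline
Setting & Measure & Linear gates & Non-linear gates\\
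\hline\hline
Any field, boolean inputs, $m=n$ & wires & $\Omega(n^2/\log n)$ & $O(n^{2-c})$\\
Any field, boolean inputs, $m\geq n^{C(\epsilon)}$ & wires & $\Omega(mn/\log m)$ & $O(mn^{\epsilon})$\\
$GF_2$, $m=n$ & width $+$ degree & $\Omega(n)$ & $O(n^{1-c})$\\
\hline\hline
\end{tabular}
\end{center}
\end{table}

\begin{thebibliography}{99}

\bibitem{Alm} J.~Alman, Kronecker products, low-depth circuits, and
matrix rigidity, in: Proc. 53rd STOC, 2021.

\bibitem{AW} J.~Alman and R.~Williams, Probabilistic rank and matrix
rigidity, in: Proc. 49th STOC, 2017.

\bibitem{BGKL} L.~Babai, A.~G\'al, P.~Kimmel and S.~Lokam,
Communication complexity of simultaneous messages, SIAM J. Comput. 33
(2003).

\bibitem{BIK} A.~Beimel, Y.~Ishai and E.~Kushilevitz, General
constructions for information-theoretic private information retrieval,
J. Comput. Syst. Sci. 71 (2005).

\bibitem{Che} D.~Cherukhin, Lower bounds for depth-2 and depth-3
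Boolean circuits with arbitrary gates, in: Proc. 3rd CSR, 2008.

\bibitem{DGW} Z.~Dvir, A.~Golovnev and O.~Weinstein, Static data
structure lower bounds imply rigidity, in: Proc. 51st STOC, 2019.

\bibitem{JS10} S.~Jukna and G.~Schnitger, Circuits with arbitrary
gates for random operators, arXiv:1004.5236, 2010.

\bibitem{JS11} S.~Jukna and G.~Schnitger, Min-rank conjecture for
log-depth circuits, J. Comput. Syst. Sci. 77 (2011); arXiv:1005.1009.

\bibitem{KU} K.~Kedlaya and C.~Umans, Fast polynomial factorization
and modular composition, SIAM J. Comput. 40 (2011).

\bibitem{Kiv} B.~Kivva, Improved upper bounds for the rigidity of
Kronecker products, in: Proc. 46th MFCS, 2021.

\bibitem{Ko} Y.~K.~Ko, Lower bounds for linear operators,
arXiv:2509.02730, 2025.

\bibitem{KW} Y.~K.~Ko and O.~Weinstein, An adaptive step toward the
multiphase conjecture, arXiv:1910.13543, 2019.

\bibitem{LS} E.~Lubetzky and U.~Stav, Nonlinear index coding
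outperforming the linear optimum, IEEE Trans. Inform. Theory 55
(2009).

\bibitem{NW} N.~Nisan and A.~Wigderson, Hardness vs randomness,
J. Comput. Syst. Sci. 49 (1994).

\bibitem{NL} Nonlinear gates help compute linear Boolean maps,
preprint, arXiv:2612.48834.

\bibitem{RBG} L.~R\'onyai, L.~Babai and M.~Ganapathy, On the number of
zero-patterns of a sequence of polynomials, J. Amer. Math. Soc. 14
(2001).

\bibitem{Str} V.~Strassen, Vermeidung von Divisionen, J. Reine Angew.
Math. 264 (1973).

\bibitem{Val} L.~G.~Valiant, Graph-theoretic arguments in low-level
complexity, in: Proc. 6th MFCS, 1977.

\end{thebibliography}

\end{document}
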